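\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title[Pseudoplanes with amenable automorphism groups]{Stable $\omega$-categorical pseudoplanes with amenable automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a stable, $\omega$-categorical structure which defines a pseudoplane and whose automorphism group is amenable and has ample generics. Thus Lachlan's conjecture on stable $\omega$-categorical theories fails even for amenable groups, and the non-amenability theorem of Evans, Hubi\v cka and Ne\v set\v ril does not extend from sparse graphs to pseudoplanes. The pseudoplane comes from a graph of large girth and infinite chromatic number. We obtain it by a predimension construction which can absorb finite structures of arbitrary density, provided that they are tree-like up to a sufficiently large scale.
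\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
A \emph{pseudoplane} is a system of points and lines in which every point is on infinitely many lines, any two points are on finitely many common lines, and the dual statements hold. A graph with no $4$-cycles and all valencies infinite gives an example: take two copies of the vertex set, with adjacency as incidence.

Lachlan \cite{La} conjectured that stable $\omega$-categorical theories are $\omega$-stable, and showed that a counterexample would interpret a pseudoplane. An $\omega$-stable, $\omega$-categorical structure interprets none \cite{CHL}. Hrushovski \cite{Hr} refuted the conjecture with his predimension construction. As noted in \cite[Section 7]{EHN}, that construction was the only known source of $\omega$-categorical pseudoplanes, stable or not.

The two kinds of structure have very different automorphism groups. In the $\omega$-stable case, partial automorphisms extend to automorphisms of finite substructures, and the group is amenable and has ample generics \cite{CHL,HHLS,KR}. On the other hand, Hrushovski's graphs are \emph{sparse}: for some $k$, any $n$ vertices span at most $kn$ edges. Evans, Hubi\v cka and Ne\v set\v ril \cite{EHN} proved that no amenable group acts oligomorphically on a sparse graph with infinite valencies. So Hrushovski's examples have no $\omega$-categorical expansions with amenable automorphism group (see also \cite{GKP}). These results suggest that topological dynamics might detect the model-theoretic dividing line, and we take this as our starting point.

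\begin{question}\label{qu}
Can an $\omega$-categorical structure with amenable automorphism group interpret a pseudoplane? Does Lachlan's conjecture hold for structures with amenable automorphism group?
\end{question}

Our main result answers both parts. The terms in (3) are recalled in Section~\ref{sec:back}.

\begin{theorem}\label{main}
Let $g\geq4$, and let $(H_n)$ be a sequence of finite graphs whose girths tend to infinity. There is a countable, homogeneous, $\omega$-categorical relational structure $M$, one of whose relations is a graph $\Gamma$, with the following properties.
\begin{enumerate}
\item The graph $\Gamma$ has girth greater than $g$ and infinite valency, and $\Aut(M)$ is transitive on its vertices and directed edges. For infinitely many $n$, the graph $H_n$ is an induced subgraph of $\Gamma$.
\item The theory of $M$ is stable and not superstable.
\item The age of $M$ has the extension property for partial automorphisms. The group $\Aut(M)$ is amenable and has ample generics.
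\end{enumerate}
\end{theorem}

Every modification of Hrushovski's example which still interprets a sparse graph of infinite valency is covered by \cite{EHN}. Our structure is therefore of a different kind.

\begin{corollary}\label{nosparse}
There is a stable, $\omega$-categorical structure which defines a pseudoplane, but which interprets no sparse graph with all valencies infinite, even using parameters.
\end{corollary}

Sparse graphs have finite chromatic number. Taking for $(H_n)$ the graphs of Erd\H os \cite{Er}, we obtain an $\omega$-categorical form of his theorem.

\begin{corollary}\label{erdos}
For every $g$ there is a stable, $\omega$-categorical graph of girth greater than $g$ and infinite chromatic number.
\end{corollary}

Amenability forces $\Gamma$ to contain finite subgraphs of arbitrarily large density. On such subgraphs, Hrushovski's predimension is negative. Our remedy is to place above a dense finite structure a new element, called a \emph{block}, whose weight restores the predimension to a prescribed positive value. Blocks have infinitely many levels, and a block may be dense in blocks of lower level. The predimension is then only meaningful on \emph{saturated} sets: those which contain every block of which they contain a large part.

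The main difficulty is to show that saturating a union of two saturated sets does not raise the predimension. In Section~\ref{sec:pre} we deduce this from a sparsity condition on the overlaps between blocks. An averaging argument then recovers the sparsity condition after each amalgamation, with no loss in the constants. Section~\ref{sec:acyclic} supplies locally tree-like finite structures in which partial automorphisms extend. In Section~\ref{sec:limit} we turn these into blocks and pass to the limit.

Several ingredients are due to others. The control of size by predimension, the Baire category choice of weights and the method for proving stability are Hrushovski's \cite{Hr}; see also \cite{Wa}. Locally tree-like extensions of partial automorphisms are due to Otto \cite{O1,O2}. We derive the version we need from a theorem of Auinger, Bitterlich and Otto \cite{ABO}. Imposing finite graphs of rapidly growing girth one after another is in the spirit of Gromov's construction of groups \cite{Gr}.

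There are two further related results. The extension property was proved in \cite{HKN} for oriented versions of Hrushovski's classes, whose limits are not $\omega$-categorical. Brenner, Hubi\v cka, Jahel and Ne\v set\v ril \cite{BHJN} recently used bilinear forms to give an $\omega$-categorical structure with amenable automorphism group and no precompact Ramsey expansion. We do not determine whether our structure has such an expansion; see Section~\ref{sec:end}.

\section{Background}\label{sec:back}

\subsection{EPPA and amenability}
A topological group is \emph{amenable} if each of its continuous actions on a non-empty compact Hausdorff space preserves a probability measure. A Polish group $G$ has \emph{ample generics} if its conjugation action on $G^n$ has a comeagre orbit for every $n$.

Let $M$ be a countable homogeneous relational structure. Its age has the \emph{extension property for partial automorphisms} (EPPA) if every finite $A\subseteq M$ lies in a finite $C\subseteq M$ such that all isomorphisms between substructures of $A$ extend to automorphisms of $C$. An \emph{$n$-system} is a finite substructure together with $n$ partial automorphisms.

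\begin{theorem}[{\cite[Proposition 6.4 and Theorem 6.2]{KR}}]\label{KR}
If the age of $M$ has EPPA, then $\Aut(M)$ has an increasing chain of compact subgroups with dense union, and so is amenable. If, for every $n$, some cofinal class of $n$-systems has the joint embedding and amalgamation properties, then $\Aut(M)$ has ample generics.
\end{theorem}

The following is used only for Corollary~\ref{nosparse}.

\begin{theorem}[{\cite[Corollary 3.11]{EHN}}]\label{EHN}
An amenable group acting continuously on a sparse graph with all valencies infinite has infinitely many orbits on pairs of vertices.
\end{theorem}

\subsection{Inverse monoids}
An inverse monoid is \emph{$F$-inverse} if each class of its least group congruence has a greatest element in the natural partial order. For a monoid of partial bijections, this order is inclusion.

\begin{theorem}[\cite{ABO}]\label{ABO}
Every finite inverse monoid is a homomorphic image of a finite $F$-inverse monoid.
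\end{theorem}

\begin{corollary}\label{premorphism}
Let $I$ be an inverse monoid of partial bijections of a finite set $B$, containing $\mathrm{id}_B$. There are a finite group $G$ and a map $\psi:G\to I$ such that
\[
\psi(1)=\mathrm{id}_B,\qquad \psi(a^{-1})=\psi(a)^{-1},\qquad \psi(a)\psi(b)\subseteq\psi(ab),
\]
and every member of $I$ is contained in some $\psi(a)$.
\end{corollary}

\begin{proof}
Take a finite $F$-inverse monoid mapping onto $I$, and let $G$ be its greatest group quotient. Let $\psi(a)$ be the image of the greatest element in the class $a$.
\end{proof}

\subsection{Generic weights}
Given real numbers $w_0,\ldots,w_j$, consider sums of terms from this list, with repetitions allowed. Let $\gamma_j(n)$ be the minimum of $1$ and all positive sums of at most $n$ terms. The list is \emph{admissible} if no non-empty sum is zero and $\sum_i\gamma_j(2^i)=\infty$.

\begin{lemma}\label{weights}
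The admissible lists form a comeagre subset of $\R^{j+1}$.
\end{lemma}

\begin{proof}
The first condition excludes countably many hyperplanes. For the second, take a rational list with common denominator $q$ and an integer $m$. Decrease each entry by a positive amount less than $2^{-m}/(2q)$. A positive sum of at most $2^m$ of the new entries exceeds $1/(2q)$. So $\sum_i\gamma_j(2^i)\geq m/(2q)$ on an open box with the rational list in its closure. As $m$ is arbitrary, the series exceeds any given bound on a dense open set.
\end{proof}

Hence the sequences with all initial segments admissible form a comeagre set $\mathcal W\subseteq\R^\omega$. Call a finite list \emph{extendable} if comeagre many of its infinite continuations lie in $\mathcal W$. The empty list is extendable, and extendable lists are admissible. By the Kuratowski--Ulam theorem, an extendable list can be lengthened to an extendable list by an entry from any prescribed non-empty open interval.

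\section{A predimension with blocks}\label{sec:pre}

\subsection{Complexes}
Fix $g\geq 4$. In a partially ordered set, write $\dn e=\{f:f\leq e\}$ and $\partial e=\dn e\setminus\{e\}$. A \emph{down-set} is a subset containing $\dn e$ whenever it contains $e$. Our partially ordered sets are labelled: each element $e$ has a \emph{level} $\ell(e)\in\{0,1,2,\ldots\}$, and isomorphisms preserve levels.

\begin{definition}\label{catalogue}
A \emph{catalogue} has, first, a finite or infinite list of \emph{cells} $\tau_0,\tau_1,\ldots$. A \emph{complex} is a finite labelled partially ordered set in which $\dn e\cong\tau_{\ell(e)}$ for every $e$. The cell $\tau_j$ is a complex with a greatest element, of level $j$. Its other elements have smaller level and form the complex $\partial\tau_j$. The cell $\tau_0$ is a single \emph{vertex}, and $\tau_1$ is an \emph{edge} above two vertices. Elements of level at least $2$ are \emph{blocks}.

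Secondly, a catalogue has real \emph{weights} $w_j$, with all finite initial lists admissible and
\[
0<w_0+w_1<w_0/g .
\]
The \emph{predimension} of a finite set $Y$ is $\delta(Y)=\sum_{e\in Y}w_{\ell(e)}$. We require that $c_j=\delta(\tau_j)$ and $N_j=|\tau_j|$ are increasing in $j$.

Finally, for each $j\geq2$ there are integers $s_j\geq2g$ and $r_j\geq3s_j$.
\end{definition}

We write $c_e,s_e,r_e$ for $c_{\ell(e)},s_{\ell(e)},r_{\ell(e)}$. Note that $c_e>0$ and $w_1<0$. Down-sets of complexes are complexes, and \emph{embeddings} are isomorphisms onto down-sets. The function $\delta$ satisfies
\[
\delta(X\cup Y)=\delta(X)+\delta(Y)-\delta(X\cap Y),
\]
and $\delta(X)\neq\delta(Y)$ whenever $X\subsetneq Y$, by admissibility. The \emph{level} $\ell(Y)$ of a complex is the least $j\geq1$ bounding the levels of its elements.

For $j\geq1$, put
\[
F_j(n)=\sum\{\gamma_j(2^i):N_j\leq2^i<n\}.
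\]
This function is non-decreasing and unbounded, and it vanishes for $n\leq N_j$. Moreover,
\begin{equation}\label{growth}
F_{j+1}(n)\leq F_j(n),\qquad F_j(2n)\leq F_j(n)+\gamma_j(n).
\end{equation}

\begin{definition}
Let $Y$ be a down-set of a complex $E$.
\begin{enumerate}
\item $Y$ is \emph{saturated} in $E$ if $|Y\cap\dn e|\leq s_e$ for every block $e\in E\setminus Y$.
\item $Y$ is \emph{thin} in $E$ if $|Y\cap\dn e|\leq r_e$ for every block $e\in E\setminus Y$.
\item $Y$ is \emph{closed} in $E$ if it is saturated and $\delta(Y')>\delta(Y)$ for every saturated $Y'\supsetneq Y$.
\end{enumerate}
\end{definition}

We use the following immediate facts without comment. Being saturated is transitive, and so is being thin. Both properties are preserved by intersecting the set and the ambient complex with a down-set. A union of at most three saturated sets is thin. Intersections of saturated sets are saturated, so each down-set $Y$ has a least saturated superset $\sat_E(Y)$. It is obtained by repeatedly adding $\dn e$ for a block $e$ which violates (1).

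For a maximal element $e$ of a complex $D$, its \emph{shared part} is
\[
\Sh_D(e)=\dn e\cap\bigcup\{\dn f:f\in D\setminus\dn e\}.
\]
This is a down-set of $\partial e$, and each of its elements lies below another maximal element of $D$. Call $e$ \emph{removable} from $D$ if it is not a block, or if $|\Sh_D(e)|\leq2s_e$.

\begin{definition}\label{good}
A complex $E$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] $\emptyset$ and all sets $\dn e$ are closed in $E$;
\item[(G2)] every non-empty thin down-set of $E$ has a removable maximal element;
\item[(G3)] $\delta(Y)\geq F_{\ell(Y)}(|Y|)$ for every saturated $Y\subseteq E$;
\item[(G4)] the vertices and edges of $E$ form a simple graph of girth greater than $g$.
\end{enumerate}
\end{definition}

Saturated subsets of good complexes are good. The complexes $\emptyset$, $\tau_0$ and $\tau_1$ are good. Whether a complex is good depends only on the catalogue up to its level.

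We do not ask that $\partial\tau_j$ be good, and in our application it may be very dense. We only ask that it be good locally.

\begin{definition}\label{sound}
A catalogue is \emph{sound} if, for each of its levels $j\geq2$:
\begin{enumerate}
\item[(S1)] every good complex of level less than $j$ with more than $s_j$ elements has predimension at least $4c_j$;
\item[(S2)] if $Y$ is a down-set of $\partial\tau_j$ with $|Y|\leq2r_j$, then $\sat_{\partial\tau_j}(Y)$ is good, and if $|Y|\leq3s_j$, then $|\sat_{\partial\tau_j}(Y)|\leq r_j$.
\end{enumerate}
\end{definition}

For the rest of this section and in Section~\ref{sec:acyclic}, we work with a sound catalogue.

\subsection{Saturation and predimension}
Call a complex \emph{regular} if all sets $\dn e$ are saturated in it. Call it \emph{collapsible} if it is regular and satisfies (G2). Down-sets of regular complexes are regular, and thin down-sets of collapsible complexes are collapsible.

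Suppose that $k$ is maximal in a complex $Q$ and that $T$ is a down-set with $\Sh_Q(k)\subseteq T\subseteq\partial k$. Then
\[
Q_T=(Q\setminus\dn k)\cup T
\]
is a down-set of $Q$. If $k$ is a block and $T$ is saturated in $\partial k$ with $|T|\leq r_k$, then $Q_T$ is thin in $Q$. The same is true if $k$ is not a block and $T=\partial k$.

\begin{lemma}\label{relative}
Let $Q$ be collapsible and let $Z\subsetneq Q$ be saturated. Then $Q$ has a maximal element $k\notin Z$ such that either $k$ is not a block, or
\[
|\Sh_Q(k)\cup(Z\cap\dn k)|\leq3s_k.
\]
\end{lemma}

\begin{proof}
Use induction on $|Q|$. Let $k$ be removable from $Q$. If $k\notin Z$, it is as required, since $Z$ is saturated.

Suppose $k\in Z$. Put $T=\sat_{\partial k}(\Sh_Q(k))$ if $k$ is a block, and $T=\partial k$ otherwise. By (S2), $Q_T$ is thin in $Q$, hence collapsible. It contains $Q\setminus Z$. Induction applied to $Q_T$ and $Z\cap Q_T$ gives an element $k'$. As $\dn k\subseteq Z$, this element is maximal in $Q$, and
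\[
\Sh_Q(k')\cup(Z\cap\dn k')\subseteq\Sh_{Q_T}(k')\cup(Z\cap Q_T\cap\dn k').
\]
So $k'$ is as required.
\end{proof}

\begin{definition}
A complex $D$ is \emph{tame} if every thin down-set $Y$ of $D$ satisfies
\begin{equation}\label{tame}
\delta(\sat_D(Y))+3\sum_e c_e\leq\delta(Y),
\end{equation}
where the sum is over the maximal elements $e$ of $D$ lying in $\sat_D(Y)\setminus Y$.
\end{definition}

The next result replaces the submodularity of the usual predimension. The extra sum in \eqref{tame} will be needed to recover (G2).

\begin{proposition}\label{glue}
Suppose that a regular complex $D$ is the union of down-sets $D'$ and $Q$, where $D'$ is tame, $Q$ is collapsible, and $Z=D'\cap Q$ is saturated in $Q$. Then $D$ is tame.
\end{proposition}

\begin{proof}
We use induction on $|Q|$, for all such triples at once. We may assume $Z\neq Q$. Take $k$ from Lemma~\ref{relative}, and put $P=\Sh_Q(k)\cup(Z\cap\dn k)$. Then $k$ is maximal in $D$ and $\Sh_D(k)\subseteq P$.

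Put $\bar P=\sat_{\partial k}(P)$ if $k$ is a block, and $\bar P=\partial k$ otherwise. By (S2), $Q_{\bar P}$ is thin in $Q$, so is collapsible. It is smaller than $Q$ and meets $D'$ in $Z$. By induction, $D_{\bar P}=D'\cup Q_{\bar P}$ is tame.

Let $Y$ be thin in $D$. In each case below, note that the maximal elements of $D$ other than $k$ remain maximal in every $D_T$.

\emph{Case 1: $k$ is not a block.} Here $D_{\bar P}=D\setminus\{k\}$. The element $k$ is never added during saturation and has no effect on which other elements are added. So \eqref{tame} follows from the inequality for $Y\setminus\{k\}$ in $D_{\bar P}$.

\emph{Case 2: $k$ is a block and $k\in Y$.} Let $Y'=Y\cap D_{\bar P}$ and $U=\sat_{D_{\bar P}}(Y')$. Every element outside $\dn k$ meets $\dn k$ only within $P\subseteq U$. Hence $\sat_D(Y)=U\cup\dn k$. The elements added to $Y$ are exactly those added to $Y'$, so \eqref{tame} follows.

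\emph{Case 3: $k$ is a block and $k\notin Y$.} The set $\bar P\cup(Y\cap\dn k)$ has at most $2r_k$ elements. By (S2), its saturation $T$ in $\partial k$ is good. Moreover $D_T=D_{\bar P}\cup T$, the intersection $D_{\bar P}\cap T=\bar P$ is saturated in $T$, and $|T|<|Q|$. A second use of the induction hypothesis shows that $D_T$ is tame.

We have $Y\subseteq D_T$; let $U=\sat_{D_T}(Y)$. If $|U\cap T|\leq s_k$, then $U$ is saturated in $D$, because $T$ is saturated in $\partial k$. In this case we are done.

Otherwise $k\in\sat_D(Y)$. The set $U\cap T$ is saturated in $T$, hence good, so (S1) gives $\delta(U\cap T)\geq4c_k$. By regularity, $T=\dn k\cap D_T$ is saturated in $D_T$. Thus $U\cup T$ is thin in $D_T$. Let $U'$ be its saturation there. As in Case 2, $\sat_D(Y)=U'\cup\dn k$. Write $\Sigma$ and $\Sigma'$ for the sums in \eqref{tame} belonging to $Y$ and to $U\cup T$ in $D_T$. Then
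\begin{align*}
\delta(\sat_D(Y))&=\delta(U')+c_k-\delta(T)\\
&\leq\delta(U\cup T)-3\Sigma'+c_k-\delta(T)\\
&=\delta(U)-\delta(U\cap T)+c_k-3\Sigma'\\
&\leq\delta(Y)-3(\Sigma+\Sigma'+c_k).
\end{align*}
Each maximal element of $D$ in $\sat_D(Y)\setminus Y$ is either $k$ or is counted in $\Sigma$ or $\Sigma'$. This proves \eqref{tame}.
\end{proof}

Taking $D'=\emptyset$, we see that collapsible complexes are tame.

\begin{corollary}\label{basic}
Let $E$ be good.
\begin{enumerate}
\item If $Y$ is thin, then $\delta(\sat_E(Y))\leq\delta(Y)$.
\item If $X$ is closed, $Y$ is saturated and $Y\not\subseteq X$, then $\delta(Y)>\delta(X\cap Y)$.
\item A subset of a closed set $X$ is closed in $X$ if and only if it is closed in $E$. Intersections of closed sets are closed.
\item For all $e_1,\ldots,e_n\in E$, we have $\delta(\sat_E(\bigcup_i\dn e_i))\leq\sum_ic_{e_i}$.
\end{enumerate}
\end{corollary}

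\begin{proof}
Part (1) follows from tameness. For (2), we have
\[
\delta(X)<\delta(\sat_E(X\cup Y))\leq\delta(X)+\delta(Y)-\delta(X\cap Y).
\]
If $X_0$ is closed in $X$ and $Y\supsetneq X_0$ is saturated, then $\delta(Y)\geq\delta(Y\cap X)\geq\delta(X_0)$, and one inequality is strict. The converse in (3) is clear. By (2), the intersection of two closed sets is closed in each of them, and hence in $E$.

For (4), add the sets $\dn e_i$ one at a time, saturating after each. If $X$ is saturated, then $\delta(X\cap\dn e)\geq0$ by (G3). So (1) gives $\delta(\sat_E(X\cup\dn e))\leq\delta(X)+c_e$.
\end{proof}

By (4) and (G3), for each $j$ there is a non-decreasing function $\Phi_j$, with $\Phi_j(n)\geq n$, such that
\begin{equation}\label{phi}
|\sat_E(Y)|\leq\Phi_j(|Y|)
\end{equation}
for every down-set $Y$ of every good complex $E$ of level at most $j$.

\subsection{Free amalgamation}
Suppose that complexes $B_1,B_2$ intersect in a common down-set $A$. Their \emph{free amalgam} is the complex $B_1\cup B_2$, where $\dn e$ is computed in either factor containing $e$.

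\begin{theorem}\label{amalg}
If $B_1,B_2$ are good and $A$ is closed in both, then their free amalgam $E$ is good, and $B_1,B_2$ are closed in $E$.
\end{theorem}

\begin{proof}
For $Y\subseteq E$, write $Y_i=Y\cap B_i$. A down-set $Y$ is saturated if and only if each $Y_i$ is saturated in $B_i$. As $A$ is saturated in both factors, a saturated subset of either factor is saturated in $E$. In particular, $E$ is regular.

If $Y$ is saturated, Corollary~\ref{basic}(2) in $B_2$ gives
\begin{equation}\label{increment}
\delta(Y)-\delta(Y_1)=\delta(Y_2\setminus A)>0\quad\text{unless }Y\subseteq B_1,
\end{equation}
and symmetrically. So closed subsets of either factor are closed in $E$. This proves (G1) and the last assertion.

For (G3), let $Y$ be saturated and contained in neither factor. Put $j=\ell(Y)$ and assume $|Y_1|\geq|Y_2|$. By \eqref{increment} and \eqref{growth},
\[
\delta(Y)\geq F_j(|Y_1|)+\gamma_j(|Y_1|)\geq F_j(2|Y_1|)\geq F_j(|Y|).
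\]

For (G4), suppose that a cycle of length at most $g$, possibly a double edge, is contained in neither factor. It contains a path with $m\leq g$ edges whose ends are in $A$ and whose other elements are in $B_1\setminus A$. The union of $A$ and this path is thin in $B_1$, since $s_j\geq2g$. Its predimension is
\[
\delta(A)+m(w_0+w_1)-w_0<\delta(A).
\]
By Corollary~\ref{basic}(1), this contradicts the fact that $A$ is closed.

It remains to prove (G2). Let $D$ be a thin down-set of $E$. Both $D_i$ are collapsible, and $D\cap A$ is saturated in $D_1$. By Proposition~\ref{glue}, $D$ is tame. In particular $E$ is tame, so by (G3) all thin down-sets of $E$ have non-negative predimension.

Suppose that $D$ is non-empty and that no element of its set $\mathcal S$ of maximal elements is removable. For $\mathcal T\subseteq\mathcal S$, let $U(\mathcal T)=\sat_D(\bigcup_{e\in\mathcal T}\dn e)$. Build this set by adding the sets $\dn e$ one at a time and saturating in $D$ after each. Adding $\dn e$ to a saturated set $X$ of $D$ gives a thin set, and raises the predimension by at most $c_e$, because $X\cap\dn e$ is saturated in $E$. Summing \eqref{tame} over the steps gives
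\[
\delta(U(\mathcal T))+3\sum_{e\in(\mathcal S\cap U(\mathcal T))\setminus\mathcal T}c_e\ \leq\ \sum_{e\in\mathcal T}c_e .
\]
The first term is non-negative, as $U(\mathcal T)$ is thin in $E$.

Now choose $\mathcal T$ uniformly at random, and fix $e\in\mathcal S$. Every element of $\Sh_D(e)$ lies below a member of $\mathcal S\setminus\{e\}$. So, for each partition of $\mathcal S\setminus\{e\}$ into two parts, at least half of $\Sh_D(e)$ lies below members of one of the parts. As $|\Sh_D(e)|>2s_e$, it follows that $e\in U(\mathcal T)\setminus\mathcal T$ with probability at least $1/4$. Taking expectations yields
\[
\frac34\sum_{e\in\mathcal S}c_e\leq\frac12\sum_{e\in\mathcal S}c_e,
\]
which is a contradiction.
\end{proof}

\section{Locally tree-like extensions}\label{sec:acyclic}

\subsection{Acyclic complexes}

\begin{definition}\label{acyclic}
Let $N\geq4$. A complex $K$ is \emph{$N$-acyclic} if it is the union of a family of down-sets, called \emph{chambers}, such that:
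\begin{enumerate}
\item[(A1)] each chamber is good, and the intersection of two chambers is closed in both;
\item[(A2)] in the graph which joins two elements of $K$ when they lie in a common chamber, every clique is contained in a chamber, and there is no induced cycle of length between $4$ and $N$.
\end{enumerate}
\end{definition}

A graph of girth greater than $N$ is $N$-acyclic, with the sets $\dn e$ as chambers. Disjoint unions of $N$-acyclic complexes are $N$-acyclic.

\begin{lemma}\label{unfold}
Let $Y$ be a down-set of an $N$-acyclic complex $K$, with $|Y|\leq N$. There is an embedding $\iota$ of $Y$ into a good complex $T$ of level at most $\ell(K)$ such that:
\begin{enumerate}
\item if $Y$ is saturated in $K$, then $\iota(Y)$ is saturated in $T$;
\item if a chamber $b$ is contained in $Y$, then $\iota(b)$ is closed in $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph in (A2) is chordal on $Y$. So its maximal cliques $Y_i$ can be arranged in a tree in which the cliques containing any given element form a subtree \cite{Ga}. Choose chambers $b_i\supseteq Y_i$. By maximality, $b_i\cap Y=Y_i$.

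Take disjoint copies of the $b_i$, and glue the copies at adjacent nodes $i,i'$ along $b_i\cap b_{i'}$. Adding one leaf of the tree at a time, Theorem~\ref{amalg} shows that the resulting complex $T$ is good and that each copy is closed in it. Let $\pi:T\to K$ be the natural map. By the subtree property, all copies of an element $y\in Y$ are identified in $T$. So $y$ has a unique preimage $\iota(y)$ under $\pi$, and $\iota$ is an embedding.

If $e\in T\setminus\iota(Y)$, then $\pi(e)\notin Y$, and $\pi$ maps $\dn e\cap\iota(Y)$ injectively into $\dn\pi(e)\cap Y$. This gives (1). For (2), the clique $b$ lies in some $b_i$ and is closed in it by (A1).
\end{proof}

\subsection{Groups without short cycles of cosets}
The following is Otto's construction \cite{O1}. We include a proof, as we need its symmetry and its retractions. If a group $W$ has generators indexed by $S$, write $W_\alpha$ for the subgroup generated by those in $\alpha\subseteq S$. By a \emph{coset} we mean a left coset of some $W_\alpha$.

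An \emph{$S$-set} is a finite set on which each $s\in S$ acts, on the right, by a permutation of order at most two.

\begin{lemma}\label{groups}
Let $S$ be finite, let $\Omega$ be an $S$-set and let $N\geq4$. There is a finite group $W$, with generators of order at most two indexed by $S$, such that:
\begin{enumerate}
\item the action of $S$ on $\Omega$ extends to $W$;
\item $W_\alpha\cap W_\beta=W_{\alpha\cap\beta}$, and pairwise intersecting cosets have a common element;
\item the intersection graph of the cosets has no induced cycle of length between $4$ and $N$;
\item if permutations of $S$ and $\Omega$ together preserve the action, then the permutation of $S$ induces an automorphism of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an $S$-set $X$, let $X|\beta$ be obtained by making the generators outside $\beta$ act trivially. Consider a finite family of $S$-sets closed under these operations, and let $W$ be the group generated by $S$ acting on their disjoint union. For each $\alpha$ there is then an endomorphism $\rho_\alpha$ of $W$ which fixes the generators in $\alpha$ and kills the others.

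This implies (2). If $u\in W_\alpha\cap W_\beta$, then $u=\rho_\alpha(u)\in W_{\alpha\cap\beta}$. So non-empty intersections of cosets are cosets, and by induction it suffices to consider three pairwise intersecting cosets. After translation they are $W_\alpha$, $W_\beta$ and $aW_\eta=bW_\eta$, with $a\in W_\alpha$ and $b\in W_\beta$. Then $\rho_\alpha(b)\in W_{\alpha\cap\beta}$ and $a^{-1}\rho_\alpha(b)=\rho_\alpha(a^{-1}b)\in W_\eta$. So $\rho_\alpha(b)$ lies in all three.

A \emph{chain} over such a group $W$ is given by sets $\alpha_1,\ldots,\alpha_m\subseteq S$, where $m\leq N$, and elements $h_i\in W_{\alpha_i}$ satisfying
\[
W_{\alpha_{i-1}\cap\alpha_i}\cap h_iW_{\alpha_i\cap\alpha_{i+1}}=\emptyset\qquad(1<i<m).
\]
Take disjoint copies $V_i$ of the $W_{\alpha_i}$, and identify $h_iu\in V_i$ with $u\in V_{i+1}$ for all $u\in W_{\alpha_i\cap\alpha_{i+1}}$. Each resulting element lies in one $V_i$ or in two consecutive ones. Let $s$ act by right multiplication on each $V_i$ with $s\in\alpha_i$, and trivially elsewhere. This makes the chain an $S$-set. Its \emph{rank} is $\max_i|\alpha_i|$.

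Let $\mathcal X_0=\{\Omega|\beta:\beta\subseteq S\}$. Given $\mathcal X_k$, with associated group $W^k$, form $\mathcal X_{k+1}$ by adding $C|\beta$ for all $\beta\subseteq S$ and all chains $C$ over $W^k$ of rank at most $k$.

We claim that the natural map $W^{k+1}_\beta\to W^k_\beta$ is an isomorphism when $|\beta|\leq k$. This is trivial for $k=0$, and we use induction. In view of the retractions, it is enough to show that a word in $\beta$ which is trivial in $W^k$ acts trivially on each such chain $C$.

Divide each $V_i$ into cosets of $W^k_{\beta\cap\alpha_i}$. By (2), each of these meets at most one of the cosets in $V_{i+1}$ and at most one in $V_{i-1}$. A non-empty overlap with the former is a coset of $W^k_{\beta\cap\alpha_i\cap\alpha_{i+1}}$. Thus each $\beta$-orbit in $C$ is, as a $\beta$-set, a chain whose index sets are consecutive sets $\beta\cap\alpha_i$.

If one of these index sets is $\beta$, then the orbit is a regular $W^k_\beta$-set. Otherwise the chain has rank at most $k-1$. By induction it is then a chain over $W^{k-1}$, and so belongs to $\mathcal X_k$ up to isomorphism. In either case the word acts trivially, proving the claim.

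Put $W=W^{|S|}$. By the claim, $W$ acts on all chains over $W$. Properties (1) and (2) hold, and (4) holds because the construction is canonical.

For (3), suppose that cosets $C_i$ of $W_{\alpha_i}$ form an induced cycle of length $m$, where $4\leq m\leq N$. Reading indices modulo $m$, choose $a_i\in C_{i-1}\cap C_i$ and put $h_i=a_i^{-1}a_{i+1}$. These data define a chain, since $C_{i-1}\cap C_{i+1}=\emptyset$. The product $h_1\cdots h_m=1$ moves $1\in V_1$ to an element of $V_m$. But $V_1$ and $V_m$ are disjoint, a contradiction.
\end{proof}

\subsection{Extending partial automorphisms}

\begin{theorem}\label{witness}
For every good complex $B$ and every $N\geq4$, there is an $N$-acyclic complex $K$, of the same level as $B$ and with $B$ as a chamber, such that every isomorphism between closed subsets of $B$ extends to an automorphism of $K$.
\end{theorem}

\begin{proof}
By Corollary~\ref{basic}(3), the isomorphisms between closed subsets of $B$ form an inverse monoid. Take $G$ and $\psi$ from Corollary~\ref{premorphism}. Let $K_0$ be the quotient of $G\times B$ by the equivalence relation
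\[
(a,x)\sim(b,y)\iff\psi(b^{-1}a)(x)=y.
\]
The image $B_a$ of $\{a\}\times B$ is a copy of $B$. Two such copies meet in a set which is closed in both, and on which their structures agree. So $K_0$ is a complex. The group $G$ acts on it by left multiplication, and $a\in G$ extends the partial map $\psi(a)$ of $B_1$.

Let $S$ be the set of two-element subsets of $G$, each acting on the set $G$ as a transposition. Take $W$ from Lemma~\ref{groups} with $\Omega=G$. It acts freely on $X=G\times W$ by $(a,w)u=(a\cdot u,wu)$. For $x\in K_0$, put
\[
S(x)=\{\{a,b\}\in S:x\in B_a\cap B_b\}.
\]
If $x\in B_a$ and $u\in W_{S(x)}$, then $x\in B_{a\cdot u}$. For $\xi=(a,w)\in X$, define the chamber
\[
b_\xi=\{(x,\xi W_{S(x)}):x\in B_a\},
\]
with the structure of $B_a$. Let $K$ be the union of the chambers. An element $(x,C)$ of $K$ lies in $b_\xi$ exactly when $\xi\in C$.

Chambers indexed by different $W$-orbits are disjoint. For $u\in W$, Lemma~\ref{groups}(2) gives a least set $\alpha\subseteq S$ with $u\in W_\alpha$. The intersection $b_\xi\cap b_{\xi u}$ corresponds to
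\[
\{x\in B_a:\alpha\subseteq S(x)\}=B_a\cap\bigcap_{b\in\bigcup\alpha}B_b,
\]
which is closed in $B_a$. By symmetry, the intersection is also closed in $b_{\xi u}$. The two structures on it agree, as both are induced from $K_0$. Thus $K$ is a complex and (A1) holds. Each $W$-orbit in $X$ is a copy of $W$, so (A2) follows from Lemma~\ref{groups}(2) and (3).

By Lemma~\ref{groups}(4), left multiplication by $a\in G$ induces an automorphism of $W$. It therefore acts compatibly on $X$ and $K_0$, giving an automorphism $\hat a$ of $K$. Each $v\in W$ also gives an automorphism $\lambda_v$ of $K$, by left multiplication on the second coordinate of $X$.

Identify $B$ with $b_{(1,1)}$. We show that $\psi(a)$ extends, and may assume $a\neq1$. Put $s=\{1,a\}$. If $x\in B_1$ is in the domain of $\psi(a)$, then $y=ax\in B_1\cap B_a$, so $s\in S(y)$. Hence $\hat a$ maps $(x,(1,1)W_{S(x)})$ to
\[
(y,(a,1)W_{S(y)})=(y,(1,s)W_{S(y)}).
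\]
So $\lambda_s^{-1}\hat a$ extends $\psi(a)$, as required.
\end{proof}

\section{The generic structure}\label{sec:limit}

\subsection{Adding a block}
Fix graphs $(H_n)$ as in Theorem~\ref{main}.

\begin{proposition}\label{add}
Suppose that a sound catalogue has last level $j-1\geq1$ and an extendable list of weights. Let $B$ be good. The catalogue can be extended by a level $j$, remaining sound and with extendable weights, so that:
\begin{enumerate}
\item $\tau_j$ is good, $c_j>j$ and $|\partial\tau_j|>s_j$;
\item $B$ is closed in $\tau_j$, and every isomorphism between closed subsets of $B$ extends to an automorphism of $\tau_j$;
\item the graph of $\tau_j$ has some $H_n$ with $n>j$ as an induced subgraph.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_{j-1}$ for the function in \eqref{phi}. Choose, in this order:
\begin{itemize}
\item a real number $c>\max(j,c_{j-1},\delta(B))$;
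\item an integer $s_j\geq\max(2g,N_{j-1},|B|)$ with $F_{j-1}(s_j)\geq4(c+1)$;
\item $r_j=\Phi(3s_j)$ and $N=\Phi(2r_j)+N_{j-1}$.
\end{itemize}
Let $K$ be the disjoint union of the complex given by Theorem~\ref{witness} for $B$ and $N$, a graph $H_n$ with $n>j$ and girth greater than $N$, and $s_j+1$ further vertices. It is $N$-acyclic. Obtain $\tau_j$ by adding a greatest element to $K$. Choose $w_j$ so that the list of weights is extendable and $c_j=\delta(K)+w_j$ lies in $(c,c+1)$.

Condition (S1) follows from (G3) and the choice of $s_j$. For (S2), let $Y_0$ be a down-set of $K$ with at most $2r_j$ elements. Saturate it in $K$ by steps $Y_0\subset Y_1\subset\cdots$, each adding one set $\dn e$. We show inductively that $|Y_i|\leq\Phi(|Y_0|)$.

If this holds for $i$, then $|Y_{i+1}|\leq N$. Take $\iota:Y_{i+1}\to T$ from Lemma~\ref{unfold}. The steps leading to $Y_{i+1}$ are also forced in $T$, so $\iota(Y_{i+1})\subseteq\sat_T(\iota(Y_0))$. The bound follows from \eqref{phi}. Thus $|\sat_K(Y_0)|\leq\Phi(|Y_0|)$, and this set is good by Lemma~\ref{unfold}(1). This proves (S2).

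We check that $\tau_j$ is good. A proper saturated subset of $\tau_j$ is a saturated subset of $K$ with at most $s_j$ elements, so is good by (S2). Together with $F_j(N_j)=0$, this gives (G3).

For $e,f\in K$, the set $\dn e\cup\dn f$ lies in a good down-set of $K$, by (S2). Hence $\dn e$ is saturated in $K$, and also in $\tau_j$ since $|\dn e|\leq s_j$. A saturated proper superset of $\dn e$ is either $\tau_j$, where $c_j>c_e$, or a good complex, in which $\dn e$ is closed. The same applies to $\emptyset$. So (G1) holds.

A thin down-set $D$ of $\tau_j$ is either $\tau_j$, whose greatest element is removable, or a thin subset of $K$ with at most $r_j$ elements. In the latter case it is thin in the good complex $\sat_K(D)$. This gives (G2). A cycle of length at most $g$ would lie in a good down-set by (S2), so (G4) holds.

Finally, Lemma~\ref{unfold}(2), applied to the sets $B\cup\dn f$ with $f\in K$, shows that $B$ is saturated in $K$. As $|B|\leq s_j$, it is saturated in $\tau_j$. Let $Y\supsetneq B$ be saturated in $\tau_j$. If $Y=\tau_j$, then $\delta(Y)>c>\delta(B)$. Otherwise $|Y|\leq s_j$, and the two parts of Lemma~\ref{unfold} give $\delta(Y)>\delta(B)$. So $B$ is closed in $\tau_j$. The other assertions hold by construction.
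\end{proof}

Start with an extendable list $w_0,w_1$ satisfying $0<w_0+w_1<w_0/g$. At stage $j\geq2$, apply Proposition~\ref{add} to the disjoint union of representatives of all good complexes of level less than $j$ with at most $j$ elements. This union is good by Theorem~\ref{amalg}. We obtain an infinite sound catalogue, which we now fix. It has the following property:
\begin{enumerate}
\item[(E)] every good complex $B$ is closed in a good complex to which all isomorphisms between closed subsets of $B$ extend as automorphisms.
\end{enumerate}

\subsection{The limit}
There are countably many good complexes up to isomorphism. By Theorem~\ref{amalg} and Corollary~\ref{basic}(3), the Fra\"{\i}ss\'e construction applies to their embeddings with closed image (see \cite{Ku}). It gives a union $\MM$ of good complexes $A_0\subseteq A_1\subseteq\cdots$, each closed in the next.

A finite subset of $\MM$ is \emph{closed} if it is closed in some, equivalently every, $A_i$ containing it. This is the same as being saturated in $\MM$ and having smaller predimension than all finite saturated proper supersets, so it is invariant under $\Aut(\MM)$. The limit has two properties:
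\begin{itemize}
\item if $A\subseteq\MM$ is finite and closed, and $A$ is closed in a good complex $B$, then $B$ embeds over $A$ onto a closed subset of $\MM$;
\item isomorphisms between finite closed subsets extend to automorphisms of $\MM$.
\end{itemize}

For finite $Y\subseteq\MM$, let $\cl(Y)$ be its least closed superset, and put $d(Y)=\delta(\cl(Y))$. If $X\supseteq Y$ is finite and saturated, then
\[
\delta(X)\geq\delta(X\cap\cl(Y))\geq d(Y).
\]
Indeed, the first inequality is Corollary~\ref{basic}(2). For the second, take a maximal set among the saturated sets of least predimension between $Y$ and $\cl(Y)$. It is closed in $\cl(Y)$, so equals $\cl(Y)$.

Regard $\MM$ as a many-sorted structure, with one sort for each level and relations for the order.

\begin{lemma}\label{omega}
The structure $\MM$ is $\omega$-categorical. A closed set containing all vertices below an element $e$ contains $e$. In particular, $e$ is determined by the vertices below it.
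\end{lemma}

\begin{proof}
For a tuple $Y$ of given sorts, Corollary~\ref{basic}(4) bounds $d(Y)$. If $e\in\cl(Y)$, then $c_e\leq d(Y)$ by (G1). As $c_j\to\infty$, the level of $\cl(Y)$ is bounded, and then (G3) bounds its size. So there are finitely many orbits on each finite product of sorts.

For the second assertion, use induction on the level of $e$, and suppose that $X$ is closed with $\partial e\subseteq X$. If $e$ is a block, then $e\in X$ because $|\partial e|>s_e$. If $e$ is an edge outside $X$, then $X\cup\{e\}$ is thin and has smaller predimension than $X$, contradicting Corollary~\ref{basic}(1). Finally, if $e$ and $f$ have the same vertices, then $e\in\dn f$ and $f\in\dn e$.
\end{proof}

\subsection{Stability}

\begin{proposition}\label{stable}
The theory of $\MM$ is stable.
\end{proposition}

\begin{proof}
Work in an elementary extension. Every finite tuple has the type of a tuple in $\MM$, so $\cl$, $d$ and the above facts about finite sets transfer. Extend $\cl$ to infinite sets by taking unions, and call a set closed if it equals its closure. By Corollary~\ref{basic}(3), whether a finite subset of a closed set $U$ is closed can be tested within $U$. Hence isomorphisms between closed sets are elementary.

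For an element $a$ and a finite closed set $Y$, put $d(a/Y)=d(aY)-d(Y)$. If $Y\subseteq Y'$ are finite and closed and $X=\cl(aY)$, then
\[
d(aY')\leq\delta(X\cup Y')\leq\delta(X)+\delta(Y')-\delta(Y).
\]
So $d(a/Y')\leq d(a/Y)$.

Let $\mathbf Y$ be an infinite closed set, and let $\lambda$ be the infimum of $d(a/Y)$ over its finite closed subsets $Y$. Choose a countable closed $Z\subseteq\mathbf Y$ whose finite closed subsets give the same infimum. Put $\mathbf X=\cl(aZ)$. Enlarging $Z$ countably many times, we may assume $\mathbf X\cap\mathbf Y=Z$.

We claim that $\mathbf X\cup\mathbf Y$ is closed. If not, it has a finite subset whose closure $U$ is not contained in it. The sets $X_1=U\cap\mathbf X$ and $Y_1=U\cap\mathbf Y$ are closed, and $U=\cl(X_1\cup Y_1)$. Thus
\[
\varepsilon=\delta(X_1\cup Y_1)-\delta(U)
\]
is non-negative. It is positive by admissibility, since $U\neq X_1\cup Y_1$.

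Choose a finite closed $Z_0\subseteq Z$ such that $d(a/Z_0)<\lambda+\varepsilon$ and $X'=\cl(aZ_0)$ contains $X_1$. Put $Z_1=X'\cap\mathbf Y$ and $Y'=\cl(Y_1\cup Z_1)$. Then $X'\cap Y'=Z_1$ and $U\cap(X'\cup Y')=X_1\cup Y_1$. The set $X'\cup Y'\cup U$ is thin, being a union of three saturated sets. Therefore
\begin{align*}
d(a/Y')&\leq\delta(X'\cup Y'\cup U)-\delta(Y')\\
&=\delta(X')-\delta(Z_1)-\varepsilon\\
&=d(a/Z_1)-\varepsilon<\lambda.
\end{align*}
This contradiction proves the claim.

The closed set $\mathbf X\cup\mathbf Y$ is the free amalgam of $\mathbf X$ and $\mathbf Y$ over $Z$. So the type of $a$ over $\mathbf Y$ is determined by $Z$ and the isomorphism type of the countable structure $(\mathbf X,a)$ over $Z$. There are thus at most $|\mathbf Y|^{\aleph_0}$ types over $\mathbf Y$, and stability follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
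Let $M$ be the set of vertices of $\MM$, with a relation for each $\Aut(\MM)$-orbit on finite tuples, and let $\Gamma$ be its graph. By Lemma~\ref{omega}, restriction embeds $\Aut(\MM)$ as a topological subgroup of the symmetric group on $M$. The image is Polish, hence closed, and so equals $\Aut(M)$. The structure $M$ is homogeneous and $\omega$-categorical.

(1) The girth condition is (G4). Vertices and copies of $\tau_1$ are closed, which gives transitivity. Amalgamating edges over a vertex shows that the valency is infinite. Every $\tau_j$ embeds as a closed set, and closed sets induce their own graphs by Lemma~\ref{omega}. So Proposition~\ref{add}(3) gives the required copies of the $H_n$.

(2) Stability follows from Proposition~\ref{stable}. A superstable $\omega$-categorical theory is $\omega$-stable \cite{La}, and then interprets no pseudoplane \cite{CHL}. So the theory of $M$ is not superstable.

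(3) Let $A\subseteq M$ be finite and put $B=\cl(A)$. Every partial automorphism of $A$ extends to an automorphism of $\MM$, and hence to an isomorphism between closed subsets of $B$. By (E), there is a finite closed $C\subseteq\MM$ containing $B$ such that all these extend to automorphisms of $C$. Automorphisms of $C$ extend to $\MM$, so they induce automorphisms of the substructure $C\cap M$. This proves EPPA, and amenability follows from Theorem~\ref{KR}.

Consider the $n$-systems induced on $C\cap M$ by $n$ automorphisms of a finite closed set $C$. We have just shown that they are cofinal. By Lemma~\ref{omega}, an embedding between two of them extends uniquely to an embedding of the complexes, which has closed image and respects the automorphisms. Automorphisms of two factors which agree on their intersection combine to an automorphism of the free amalgam. By Theorem~\ref{amalg}, these systems therefore have the joint embedding and amalgamation properties. Theorem~\ref{KR} gives ample generics.
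\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{nosparse} and~\ref{erdos}]
If a graph is interpreted in $M$ with parameters, their stabilizer acts continuously on it, with finitely many orbits on pairs. This stabilizer is open in $\Aut(M)$, hence amenable. So Theorem~\ref{EHN} gives Corollary~\ref{nosparse}.

For Corollary~\ref{erdos}, choose $H_n$ with girth and chromatic number at least $n$ \cite{Er}. The graph $\Gamma$ has infinite chromatic number, and as a reduct of $M$ it is stable and $\omega$-categorical.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We have shown that a pseudoplane is no obstacle to amenability or EPPA in an $\omega$-categorical structure. We have not settled the corresponding question for the Ramsey property.

\begin{question}
Is there an $\omega$-categorical structure with extremely amenable automorphism group which interprets a pseudoplane?
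\end{question}

The proof of Proposition~\ref{add} accepts any $N$-acyclic complex as part of a new block. So the missing ingredient appears to be a Ramsey analogue of Theorem~\ref{witness}. For colourings of the edges of graphs, a result of this kind is the girth Ramsey theorem of Reiher and R\"odl \cite{RR}.

The blocks of $\MM$ need not be definable from $\Gamma$. Thus we obtain an amenable oligomorphic subgroup of $\Aut(\Gamma)$, which is what Theorem~\ref{EHN} forbids for sparse graphs, but we do not describe the whole group.

\begin{question}
Is $\Aut(\Gamma)$ amenable?
\end{question}

Finally, the finite complexes in Theorem~\ref{witness} extend partial automorphisms of a single chamber. They need not satisfy extension axioms over tuples from distant chambers.

\begin{question}
Is there a pseudofinite, stable, $\omega$-categorical structure which is not $\omega$-stable?
\end{question}

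\end{document}
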